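\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\tO}{\tilde O}
\newcommand{\hO}{\hat O}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ball}{\mathit{Ball}}
\newcommand{\In}{\mathit{In}}
\newcommand{\Out}{\mathit{Out}}

\begin{document}
\title{Distributed Exact Shortest Paths:\\ A Faster Algorithm and a Lower Bound Beyond $\sqrt n+D$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The best known CONGEST algorithms for exact single-source shortest paths take $\tO(\sqrt n+D)+n^{2/5+o(1)}D^{2/5}$ rounds on an $n$-vertex network with hop-diameter $D$ and polynomially bounded weights. The best known lower bound is $\tilde\Omega(\sqrt n+D)$. We improve both.

For $D=n^\delta$ with $1/4<\delta<2/3$, and any fixed $\eps>0$, our algorithm takes $O(n^{\tau+\eps})$ rounds, where $\tau=\frac29\big(3+\delta-\sqrt{6\delta-8\delta^2}\big)$. This is a polynomial improvement wherever a polynomial gap remained. For $D=\sqrt n$ the exponent drops from $3/5$ to $5/9+\eps$.

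We also prove that $\tO(\sqrt n+D)$ time is impossible: undirected networks of hop-diameter $\Theta(\sqrt n)$ can require $\sqrt n\cdot2^{\Omega(\log^{1/3}n)}$ rounds. The same construction gives a super-polylogarithmic pass lower bound for semi-streaming reachability and exact shortest paths.
\end{abstract}

\section{Introduction}

\subsection{Single-Source Shortest Paths}

In the CONGEST model an $n$-vertex network computes in synchronous rounds, and each edge carries $O(\log n)$ bits per round. A vertex initially knows only its incident edges. In the \emph{single-source shortest paths} (SSSP) problem it must learn its exact distance from a given source. Weights are nonnegative integers bounded by a polynomial in $n$. Edges may have directions, which constrain paths but not messages, and $D$ is the hop-diameter of the underlying undirected network.

The problem requires $\tilde\Omega(\sqrt n+D)$ rounds \cite{PR,DHK}. Elkin \cite{Elk} gave the first sublinear algorithm, with time $O((n\log n)^{5/6}+D^{1/3}(n\log n)^{2/3})$. Improvements followed in \cite{GL,FN,CM}. To our knowledge the best bound so far is
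\begin{equation}\label{eq:old}
\tO(\sqrt n+D)+n^{2/5+o(1)}D^{2/5}.
\end{equation}
It is due to Cao and Fineman \cite{CF} and to Rozho\v n et al.\ \cite{RHM}, building on the directed hopsets of \cite{CFR}. It is almost optimal for $D\le n^{1/4}$ and for $D\ge n^{2/3}$.

We improve (\ref{eq:old}) everywhere in between. For $D=n^\delta$ with $1/4\le\delta\le2/3$, our randomized algorithm solves directed SSSP in $O(n^{\tau(\delta)+\eps})$ rounds (Theorem \ref{thm:main}), where
\begin{equation}\label{eq:tau}
\tau(\delta)=\tfrac29\Big(3+\delta-\sqrt{6\delta-8\delta^2}\Big).
\end{equation}
This function is strictly convex, and the old exponent $\frac25(1+\delta)$ is its chord. At $\delta=1/2$ the exponent is $5/6$ in \cite{Elk}, $3/5$ in (\ref{eq:old}), and $5/9$ here.

The natural goal for this line of work is $\tO(\sqrt n+D)$ time, which is attained for $(1+\eps)$-approximate distances in undirected graphs \cite{BKKL}. Our second result rules it out for exact distances. For infinitely many $n$, exact SSSP in undirected networks with $D=\Theta(\sqrt n)$ requires
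\[
(\sqrt n+D)\cdot 2^{\Omega(\log^{1/3}n)}
\]
rounds (Theorem \ref{thm:lower}).

A gap of up to $n^{1/18+\eps}$ remains, and we do not know whether $(\sqrt n+D)n^{o(1)}$ rounds suffice. Also, Elkin's bound is independent of the magnitude of the weights, whereas ours, like (\ref{eq:old}), is for polynomially bounded weights.

\subsection{Extensions and Applications}

\paragraph{Rounds versus communication.}
Both results come from studying SSSP on a $k$-vertex graph whose vertices broadcast $ck$ words in total, in $\beta$ rounds. Behind (\ref{eq:old}) is the trade-off $\log c+2\log\beta\approx\log k$. Theorem \ref{thm:trade} improves it to
\[
\sqrt{\log c}+\sqrt{2\log\beta}\approx\sqrt{\log k}.
\]

\paragraph{Streaming model.}
With $\tO(n)$ memory, directed reachability and exact distances in unweighted undirected graphs require $2^{\Omega(\log^{1/3}n)}$ passes (Section \ref{sec:graph}). The previous lower bound was $\Omega(\log n/\log\log n)$ \cite{GO}. The best upper bound is $n^{1/3+o(1)}$ \cite{HLMT}.

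\subsection{Technical Overview}

We describe the ideas for reachability. After adding few shortcuts, one can cover a $k$-vertex graph by \emph{blocks} of size $N=k/B^2$ so that a search crosses about $B$ blocks. Broadcasting every block gives the old trade-off.

Instead, we choose $M$ random \emph{pivots} and $M$ random \emph{targets} in each block, and search from and to them in advance. When the main search enters the block, it immediately marks all descendants of the pivots it can reach. Only about $N/M$ vertices lie between an entry vertex and an unmarked target, since otherwise one of them would be a pivot. A vertex that leads to no unmarked target leads to only about $N/M$ unmarked vertices. So the rest of the search breaks into problems of size $N/M$. These problems depend on the entry vertices, unlike the edges of a hopset.

The preprocessing costs a factor $M$ in words, but it runs in all blocks at once. The main search costs a factor $B$ in rounds, but it is a single search. Thus the problem size falls by $B^2M$, while each branch of the recursion pays only one of the two factors.

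For the lower bound, we use hard instances to hide a direction $p$. We lay many further hard instances along lines of a grid, so that they share vertices, and only those in direction $p$ affect the answer. There are too many directions to work on them all. The players must first find $p$ and then start afresh, so each level of the construction doubles the number of rounds.

\subsection{Related Work}

Section \ref{sec:blocks} adapts the decomposition of Jambulapati, Liu and Sidford \cite{JLS}, which builds on \cite{Fin} and was extended to weights in \cite{CFR}. Stopping it at small blocks appears in \cite{ABGS,HLMT}. Hoppenworth et al.\ \cite{HLMT} also charge the work in a block to newly settled vertices, as we do in Section \ref{sec:sweep}. Their method saves memory, while the total amount of data it loads follows the old trade-off. Bodwin and Samborska \cite{BS} study the communication needed to compute shortcut sets. We also use random shifts \cite{MPX} and Nanongkai's skeleton \cite{Nan}. Our passage from approximate to exact distances follows the approach of \cite{KS,CF,RHM}, with ball growing in the spirit of \cite{BEL}.

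The lower bound uses lines with equal-norm directions, in the manner of Behrend and of Hesse \cite{Hes}. Selecting a hidden part of a dense graph by gadgets on both sides of it is an idea of \cite{AR,CKP,AS}. We analyze our construction in a query model and apply the lifting theorem of \cite{CFKMP}. The network and its simulation follow \cite{PR,DHK,NDP}.

\subsection{Structure of the Paper}

Section \ref{sec:model} sets up the model and basic tools. Section \ref{sec:pre} preprocesses one block, Section \ref{sec:sweep} searches through many blocks, and Section \ref{sec:blocks} constructs them. Section \ref{sec:bounds} derives the upper bounds, and Section \ref{sec:lower} proves the lower bound. Two proofs are deferred to Appendix \ref{app}.

\section{The Blackboard Model}\label{sec:model}

Until Section \ref{sec:lower}, graphs are directed and have nonnegative integer weights $w\le n^{O(1)}$. We write $d(u,v)$ for distance and $\Ball(S,r)$ for the set of vertices at distance at most $r$ from $S$. The symbols $\tO$ and $\hO$ hide factors $\log^{O(1)}n$ and $n^{o(1)}$. ``Whp'' means with probability $1-n^{-C}$, for a constant $C$ of our choice. We assume that $n$ is large, and fix
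\[
\kappa=2^{\lceil\sqrt{\log n}\rceil},\qquad Q=2^{\lceil\log^{0.9}n\rceil}.
\]

In the \emph{blackboard model} each vertex knows its incident edges. In each round it may write any number of $O(\log n)$-bit words on a public board. An algorithm has \emph{cost} $(\beta,c)$, where $\beta,c\ge1$, if on $N$ vertices it succeeds whp with $\beta$ rounds and $cN$ words. A vertex may simulate several copies of itself. When instances run in parallel, only their words add up.

The problem SP \emph{of range $\Delta$} is the following. Given labels $\ell:V\to\{0,\dots,\Delta\}$, publish
\[
d_\ell(v)=\min_u\{\ell(u)+d(u,v)\}\qquad\text{for all }v.
\]
If no range is mentioned, it is $n^{O(1)}$. We use two routine operations.

\paragraph{Windows.}
Range $j\Delta$ reduces to $j$ calls of range $\Delta$. Before \emph{window} $t$, which is the interval $[t\Delta,(t+1)\Delta)$, the vertices with $d_\ell<t\Delta$ are \emph{settled}. Relax the edges leaving them. Then call the solver on the labels that fall in the window, reduced by $t\Delta$, giving label $\Delta$ to all other vertices. This settles all vertices whose value $d_\ell$ lies in the window.

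\paragraph{Alternations.}
A family of vertex sets, called \emph{clusters}, \emph{covers} a path in $t$ \emph{pieces} if deleting $t-1$ of its edges leaves subpaths that each lie in a cluster. An \emph{alternation} relaxes every edge once and then solves SP inside every cluster from the current labels. Each vertex keeps its smallest label. Thus $t$ alternations propagate a label along any path covered in $t$ pieces.

\medskip
Our clusters come from a directed version of random shifts, proved in Appendix \ref{app}.

\begin{lemma}\label{lem:shift}
Let $r,\eta>0$. Suppose that each of $n^{O(1)}$ centers $y$ has a function $h_y:V\to[0,\infty]$, and that $\min_y h_y(v)\le2r$ for all $v$. There is a distribution of delays $\ell_y$, not depending on these functions, with the following properties. The delays are multiples of $\eta$ and whp lie in $[0,r]$. Let each $v$ join a center minimizing $\ell_y+h_y(v)$, with arbitrary tie-breaking. Let $P$ be a fixed path with $w(P)+\eta|P|=O(r)$, on each edge of which every $h_y$ grows by at most the edge's weight. Then the expected number of edges of $P$ whose ends join different centers is $O(\log n)$.
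\end{lemma}

By Markov's inequality, whp one of $O(\log n)$ independent such partitions covers $P$ in $O(\log n)$ pieces.

For positive weights, take all vertices as centers, with $h_y=d(y,\cdot)$ and $\eta=1$. One SP call of range $r$ computes the partition: afterwards each vertex whose label improved publishes a tight incoming edge. We call $O(\log n)$ such partitions an \emph{$r$-cover}. Each of its clusters lies in a ball of radius $r$. Whp every pair at distance at most $2r$ has a shortest path covered in $O(\log n)$ pieces.

\begin{lemma}\label{lem:split}
Let $H$ have $N$ vertices and positive weights, and let $z>0$. There is a procedure $\mathrm{Split}(H,z,r)$ that declares each vertex light or heavy and computes an $r$-cover of the subgraph induced by the light vertices. Whp every heavy $u$ has $|\Ball(u,r)|>z/4$, and every cluster has at most $z$ vertices. It makes $\tO(1+N/z)$ SP calls of range $r+1$, in two batches, on induced subgraphs of $H$ and of its reverse.
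\end{lemma}
\begin{proof}
Sample vertices with probability $\min\{1,C\log n/z\}$ and search backward from each sampled vertex. This estimates all sizes $|\Ball(u,r)|$. Call $u$ light if its estimate is at most $z/2$. By Chernoff's bound, heavy vertices have balls larger than $z/4$ and light ones have balls of size at most $z$.
\end{proof}

\begin{lemma}\label{lem:balls}
Suppose SP on at most $N_0$ vertices has cost $(\beta,c)$. If all balls of radius $\Delta$ in $H$ have at most $N_0$ vertices, then SP of range $\Delta$ on $H$ has cost $\tO(\beta,c)$.
\end{lemma}
\begin{proof}
Let $N=|V(H)|$. Replace $w,\ell,\Delta$ by $Nw+1,N\ell,N\Delta$. Weights become positive, the hypothesis is preserved, and dividing by $N$ and rounding down recovers the answer. Range 1 is now trivial. For $r=1,2,4,\ldots\le\Delta$, use the solver of range $r$ to compute an $r$-cover, and store it. Its clusters have at most $N_0$ vertices, and $O(\log n)$ alternations over them solve any instance of range $2r$.
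\end{proof}

\section{Preprocessing a Block}\label{sec:pre}

Let $H$ have positive weights and at most $MN_0$ vertices. Sample two independent sets, the \emph{pivots} $X$ and the \emph{targets} $Y$, at rate $\min\{1,C\log n/N_0\}$. Whp both have size $\tO(M)$. A \emph{lens} is a set of the form $\{v:d(u,v)+d(v,y)\le\theta\}$. There are polynomially many lenses, so whp each lens without a pivot has at most $N_0$ vertices.

We publish $O(\log n)$ independent sets of delays for the centers $Y\cup\{*\}$, drawn as in Lemma \ref{lem:shift} with $r=1$ and $\eta=1/|V(H)|$. Multiplied by $r$, they serve for any radius $r$. We regard these delays as part of $Y$.

Let $H^*$ be $H$ with an extra edge $(u,v)$ of weight $\min_{x\in X}\{d(u,x)+d(x,v)\}$ whenever $u\ne v$ and this is finite. It has the same distances as $H$. The next lemma is the main step of the algorithm.

\begin{lemma}\label{lem:query}
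Suppose SP on at most $N_0$ vertices has cost $(\beta,c)$, and all distances up to $2\Delta$ to and from $X\cup Y$ are public. Let a set $W\subseteq V(H)$ and labels $\ell$ of range $\Delta$ on $W$ be chosen independently of $Y$. Then SP on $H^*[W]$ has cost $\tO(\beta,c)$.
\end{lemma}
\begin{proof}
Multiply all weights, all labels and $\Delta$ by 16. Let $d^*$ be the required answer, and let $d$ denote distance in $H$. The function
\[
U(v)=\min\Big\{\Delta,\ \min_{u\in W,\,x\in X}\{\ell(u)+d(u,x)+d(x,v)\}\Big\}
\]
on $V(H)$ is public and independent of $Y$. It satisfies $U(v)\le U(u)+d(u,v)$. So the \emph{reduced weights} $w(u,v)+U(u)-U(v)$ are nonnegative. Their distances are $d'(u,v)=d(u,v)+U(u)-U(v)$.

For $v\in W$ call $g(v)=U(v)-d^*(v)\ge0$ the \emph{gain} of $v$. If $g(v)>0$, an optimal path to $v$ uses no extra edge, and so it lies in $H[W]$. Along this path the gain falls by exactly the reduced weights. For every $u\in W$ and pivot $x$ we have $U(x)\le d^*(u)+d(u,x)$, that is,
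\begin{equation}\label{eq:gain}
d'(u,x)\ge g(u).
\end{equation}

Start with the labels $\min\{\ell,U\}$, which are correct where the gain is zero. We run a phase for each power of two $r$, from the least one with $8r\ge\Delta$ down to $2$. Phase $r$ makes the labels correct for gains in $(4r,8r]$. Since $4r\le\Delta$, all reduced distances up to $4r$ to pivots and targets are public.

Let $W_r$ consist of the $u\in W$ with $d'(u,x)>4r$ for all pivots $x$. Partition $W_r$ by Lemma \ref{lem:shift}, with $h_y(u)=d'(u,y)$ for $y\in Y$ and $h_*=2r$. A vertex $u$ that joins a target $y$ has $d'(u,y)\le3r$, so no communication is needed. Let $H_r$ consist of the edges of $H$ inside the parts, with reduced weights.

We claim that the ball of radius $r/2$ around any $u$ in $H_r$ has at most $N_0$ vertices.
\begin{itemize}
\item If $u$ joined $*$, then $d'(u,y)\ge r$ for all targets $y$. The set $\{v:d'(u,v)\le r/2\}$ is independent of $Y$ and misses $Y$. Whp all such sets have size at most $N_0$.
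\item If $u$ joined a target $y$, the ball lies in $\{v:d'(u,v)+d'(v,y)\le4r\}$. This set is a lens, because $U(v)$ cancels. It contains no pivot, because $u\in W_r$.
\end{itemize}

Now let $g(v)\in(4r,8r]$, and fix an optimal path to $v$. Its vertices of gain at most $8r$ form a suffix. This suffix has reduced length at most $4r$, and it lies in $W_r$ by (\ref{eq:gain}). Its first vertex has a correct label after one relaxation. Apply Lemma \ref{lem:shift} to the reversed suffix: whp one of our $O(\log n)$ partitions covers it in $O(\log n)$ pieces. So $O(\log n)$ alternations over the corresponding graphs $H_r$ complete the phase.

In these calls a vertex with current gain $\hat g$ gets the label $8r-\hat g$, truncated to $[0,4r]$. An output $\lambda<4r$ certifies gain at least $8r-\lambda$. Each call is made with eight windows and Lemma \ref{lem:balls}.
\end{proof}

The lemma also supplies the distances that it needs.

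\begin{lemma}\label{lem:pre}
Suppose SP on at most $N_0$ vertices has algorithms of costs $(\beta_1,c_1)$ and $(\beta_2,c_2)$. After preprocessing of cost $\tO(\beta_1,Mc_1)$, the extra edges of $H^*$ are public. From then on, SP on an induced subgraph of $H^*$ or of its reverse has cost $\tO(\beta_2,c_2)$, for inputs independent of $Y$.
\end{lemma}
\begin{proof}
Distances up to 2 are found by relaxing edges. Suppose the distances up to $2\Delta$ to and from $X\cup Y$ are public. Lemma \ref{lem:query}, with $W=V(H)$ and the first algorithm, solves range $\Delta$ in $H$ and in its reverse. Five windows extend the distances to $4\Delta$. We do this for all of $X\cup Y$ in parallel, and repeat $O(\log n)$ times.

The inputs arising in a search from a given vertex depend only on that vertex and on $H$. A union bound over all vertices therefore covers the searches from targets too. Later calls use Lemma \ref{lem:query} with the second algorithm.
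\end{proof}

The answers are exact, so they do not depend on $Y$. Hence polynomially many calls may be chosen adaptively from earlier answers: apply the union bound to the execution in which all answers are correct.

\section{Computing Distances in Blocked Graphs}\label{sec:sweep}

A graph with positive weights is \emph{$(N_1,r)$-blocked} if it has a public partition into \emph{blocks} of at most $N_1$ vertices, and every edge between blocks weighs at least $r$. Its subgraphs and its reverse are blocked too.

We solve SP of range $Br$ in such a graph by a sweep with windows of width $r$. A vertex writes its label only when the label is new and lies in the current window. The part of a shortest path inside one window stays in one block. For $N_1=1$ the sweep therefore has cost $O(B,1)$.

For $N_1=MN_0$ we preprocess every block $H$ by Lemma \ref{lem:pre} and replace it by $H^*$. Solving every block in every window would cost a factor $B$ in words. We avoid this with the following recursive structure.

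\paragraph{Building.}
To build a structure on a subset $C$ of a block, with size bound $z\ge|C|$, first discard the settled vertices of $C$. Then run $\mathrm{Split}(H^*[C],z/\kappa,r)$ and build a structure on each cluster, with bound $z/\kappa$. Initially we build on every block, with $z=N_1$. There are no clusters once $z<\kappa$, so the depth is $O(\sqrt{\log n})$. At any time a vertex lies in at most $(\log n)^{O(\sqrt{\log n})}=n^{o(1)}$ structures.

\paragraph{Querying.}
In each window we query every block. A query to $C$ performs $O(\log n)$ alternations, in which the clusters of $C$ are queried recursively. If a heavy vertex of $C$ then has a label in the window, $C$ is \emph{triggered}. Suppose this happens in window $t$. The current query, and all further queries to $C$ in windows $t$ and $t+1$, are answered directly by an SP call on $H^*[C]$. The structure is rebuilt before window $t+2$.

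\begin{lemma}\label{lem:sweep}
Under the hypothesis of Lemma \ref{lem:pre}, SP of range $Br$ on an $(MN_0,r)$-blocked graph has cost $\hO(\beta_1+B\beta_2,\ Mc_1+c_2)$.
\end{lemma}
\begin{proof}
Let $u,v\in C$ have their values $d_\ell$ in the current window, with $d_\ell(v)=d_\ell(u)+d_{H^*[C]}(u,v)$. We show by induction on $z$ that if $u$ has its correct label before a query to $C$, then $v$ does afterwards. Take a shortest $u$--$v$ path in $H^*[C]$. If all its vertices are light, an equally short path is covered in $O(\log n)$ pieces. The vertices of that path lie in the window, so none has been discarded, and the induction hypothesis applies to each piece. Otherwise the same argument gives the first heavy vertex on the path its label, and $C$ is solved directly. This proves correctness.

A window makes $n^{o(1)}$ consecutive relaxations and SP calls, including those for rebuilding. So it takes $\hO(\beta_2)$ rounds. A vertex that writes a relaxed label is settled in the same window, and hence it writes $n^{o(1)}$ such labels in all. The initial build takes $\hO(c_2)$ words per vertex.

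A trigger with bound $z$ takes $\hO(c_2z)$ words, including the recursive rebuilding. Its heavy vertex has more than $z/(4\kappa)$ vertices within distance $r$. All of them were unsettled when the structure was built, and all are settled by the end of window $t+1$. Charge $\hO(c_2)$ words to each. A vertex settled in window $t'$ is charged only by structures that contain it and exist in window $t'-1$ or $t'$. There are $n^{o(1)}$ of these.
\end{proof}

\section{Computing the Blocks}\label{sec:blocks}

We now reduce general graphs to blocked ones. A \emph{shortcut} is a public edge whose weight is the length of some path between its ends.

\begin{lemma}\label{lem:level}
Let $H$ have $N$ vertices and positive weights. With $\tO(\kappa^2)$ SP calls of range $O(\kappa^2\Delta)$ on subgraphs of $H$ and of its reverse, one can compute shortcuts and clusters with the following properties whp. Each cluster has $O(N/\kappa)$ vertices, and each vertex lies in $\tO(1)$ clusters. For all $s,t$ with $0<d(s,t)\le\Delta$, one of the following holds.
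\begin{enumerate}
\item At most two shortcuts form an $s$--$t$ path of length $O(\kappa^2)\,d(s,t)$.
\item Some shortest $s$--$t$ path is covered in $\tO(\kappa)$ pieces, whose clusters $C_j$ satisfy $\sum_j\sqrt{|C_j|}=\tO(\sqrt N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each power of two $r\le2\Delta$ we make $O(\log n)$ independent trials. A trial picks $\theta$ uniformly from $[\kappa^2r,2\kappa^2r]$ and samples a set $S$ at rate $\min\{1,C\kappa\log n/N\}$. It computes the distances up to $3\kappa^2r$ to and from each vertex of $S$, and makes them shortcuts. Put
\[
\In(v)=\{x:d(x,v)\le\theta\},\qquad \Out(v)=\{x:d(v,x)\le\theta\}.
\]
Group the vertices into \emph{classes} by the pair $(\In(v)\cap S,\Out(v)\cap S)$. Whp, for $u,v$ in one class, both $\In(u)\triangle\In(v)$ and $\Out(u)\triangle\Out(v)$ have size at most $N/\kappa$. Let $H'$ consist of the edges inside classes. The trial outputs the clusters of $\mathrm{Split}(H',z,r)$ for all powers of two $z\in[N/\kappa^2,48N/\kappa]$.

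Fix a shortest $s$--$t$ path $P$ of length in $(r/2,r]$. For $x\in S$ and an edge $(u,v)$ of $P$, each of the events $d(x,u)\le\theta<d(x,v)$ and $d(v,x)\le\theta<d(u,x)$ has probability at most $w(u,v)/(\kappa^2r)$. As $|S|=\tO(\kappa)$, whp some trial has no such event. In that trial $\In\cap S$ only grows along $P$, and $\Out\cap S$ only shrinks. So $P$ splits into consecutive subpaths $P_1,\dots,P_m$ lying in distinct classes, with $m\le2|S|+1$.

Call $x$ a \emph{bridge} if $d(s,x),d(x,t)\le3\kappa^2r$. If $S$ contains a bridge, the first alternative holds. So we may assume that there are at most $N/\kappa$ bridges.

Let $u_i$ be the first vertex of $P_i$, and let $Z_i$ be the part of $\Ball(u_i,2r)$ in the class of $u_i$. These sets are disjoint; let $Z=\sum_i|Z_i|$. There are at least $Z^2/2$ pairs $(a,b)$ with $a\in Z_i$, $b\in Z_j$ and $i\le j$. Each has $b\in\Out(u_i)$, and so it satisfies one of
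\[
b\in\Out(u_i)\setminus\Out(a),\qquad a\in\In(b)\setminus\In(u_j),\qquad a\in\In(u_j).
\]
In the last case $a$ is a bridge. Each case thus accounts for at most $ZN/\kappa$ pairs, and $Z\le6N/\kappa$.

The radius-$r$ balls in $H'$ around vertices of $P_i$ lie in $Z_i$. So all of $P_i$ is light for some $z_i\le8|Z_i|+2N/\kappa^2$. An equally short path is then covered in $O(\log n)$ pieces, by clusters of size at most $z_i$. Finally, by the Cauchy--Schwarz inequality, $\sum_i\sqrt{z_i}\le(m\sum_iz_i)^{1/2}=\tO(\sqrt N)$.
\end{proof}

Start with the cluster $V(H)$, and apply the lemma recursively to the subgraph induced by every cluster with more than $N_1$ vertices. Call the other clusters \emph{final}. The depth is $O(\sqrt{\log n})$, so the clusters have total size at most $\Gamma N$, where $\Gamma=2^{O(\sqrt{\log n}\log\log n)}$.

Follow a pair with $d(s,t)\le\Delta$ through the recursion. At depth $i$ its pieces satisfy $\sum\sqrt{|C|}\le(\log n)^{O(i)}\sqrt N$. Hence at most $(\log n)^{O(i)}\sqrt{N/N_1}$ of them are in non-final clusters, and each of these is either replaced by shortcuts or split into $\tO(\kappa)$ pieces. We obtain:
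\begin{quote}
$(\star)$ There is an $s$--$t$ walk of length $O(\kappa^2)\,d(s,t)$ made of at most $\Gamma\lceil\sqrt{N/N_1}\rceil$ \emph{items}. An item is an edge, a shortcut, or a path inside a final cluster.
\end{quote}

This construction needs SP calls, which we supply by increasing the radius gradually. A \emph{$K$-approximate ball} around $S$ of radius $R$ is any set between $\Ball(S,R)$ and $\Ball(S,KR)$.

\begin{lemma}\label{lem:approx}
Suppose SP of range $Q^3Br$ on $(N_1,r)$-blocked graphs has cost $(\beta,c)$, for every $r$. Then $K$-approximate balls, with $K=2^{O(\log^{0.6}n)}$, can be computed at cost $\hO(\beta,c)$ in graphs $G$ with positive weights and $N\le B^2N_1$ vertices.
\end{lemma}
\begin{proof}
Let $B'=QB$. The graph $G_0=G$ is $(N_1,1)$-blocked by singletons, so one call suffices if $R\le B'$. Otherwise put $r_i=\min\{Q^i,\lceil R/B'\rceil\}$. This sequence reaches its last value at some $L=O(\log^{0.1}n)$.

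Given an $(N_1,r_i)$-blocked graph $G_i$, run the construction above on it with $\Delta=B'r_{i+1}$. Its calls have range at most $Q^3Br_i$. The graph $G_{i+1}$ consists of:
\begin{itemize}
\item the vertices of $G_i$, as singleton blocks;
\item the edges of $G_i$ and the shortcuts, each made heavier by $r_{i+1}$;
\item a separate copy of $G_i[C]$, as a block, for every final cluster $C$;
\item edges of weight $r_{i+1}$, in both directions, between each vertex and its copies.
\end{itemize}
It is $(N_1,r_{i+1})$-blocked, and no distance of $G_i$ has decreased. Since $(\Gamma+1)^{L+1}=o(Q)$, every $G_i$ has at most $QN$ vertices, and the walks in $(\star)$ have at most $B'$ items.

A shortest path of length $\lambda$ in $G_i$ splits greedily into at most $1+\lambda/\Delta$ segments of length at most $\Delta$, joined by single edges. Replace each segment by the walk from $(\star)$. Each item costs at most $2r_{i+1}$ extra in $G_{i+1}$, so the new length is $O(\kappa^2)(\lambda+B'r_{i+1})$. By induction, on vertices of $G$,
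\[
d_G\le d_{G_L}\le O(\kappa^2)^L(d_G+2R).
\]
So the vertices of $G$ within distance $KR$ of $S$ in $G_L$ form the required set, for a suitable $K=O(\kappa^2)^L$. One more call finds them.
\end{proof}

\section{Improved Bounds}\label{sec:bounds}

Approximate balls suffice for exact distances. The proof is in Appendix \ref{app}.

\begin{lemma}\label{lem:exact}
Let $K=2^{O(\log^{0.6}n)}$. SP on a graph $G$ with at most $n$ vertices reduces to $n^{o(1)}$ computations of $K$-approximate balls in subgraphs of $G$ with modified positive weights. Between these computations each vertex announces $O(1)$ words to its neighbors.
\end{lemma}

Combining Lemmas \ref{lem:sweep}, \ref{lem:approx} and \ref{lem:exact} gives our recursion. If SP on $N_0$ vertices has costs $(\beta_1,c_1)$ and $(\beta_2,c_2)$, then
\begin{equation}\label{eq:rec}
\text{SP on }B^2MN_0\text{ vertices has cost }\ \hO(\beta_1+B\beta_2,\ Mc_1+c_2).
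\end{equation}
There are two base cases for $N$ vertices. Publishing all edges has cost $O(1,N)$. The sweep with singleton blocks, with Lemmas \ref{lem:approx} and \ref{lem:exact}, has cost $\hO(\sqrt N,1)$.

Let $q\ge1$ and $T_i=i(i+1)/2$. We claim that, for all fixed integers $i,j\ge0$,
\[
\text{SP on }q^{T_{i+j}}\text{ vertices has cost }\ \hO\big(q^{T_j/2},\,q^{T_i}\big).
\]
For $i=0$ or $j=0$ this is a base case. Otherwise apply (\ref{eq:rec}) with $M=q^i$, $B=q^{j/2}$ and $N_0=q^{T_{i+j-1}}$. Take the algorithm for $(i-1,j)$ as the first one and the algorithm for $(i,j-1)$ as the second. The depth of this recursion is constant, so weights stay polynomial and the total overhead is $n^{o(1)}$.

Setting $q=n^{2/m^2}$, $i=\lceil m\sqrt\gamma\rceil$ and $j=\lceil m\sqrt{2\rho}\rceil$, for a large constant $m$, gives the following trade-off.

\begin{theorem}\label{thm:trade}
For $\gamma,\rho\in[0,1]$ and fixed $\eps>0$, SP on graphs with at most $\min\{n,\,n^{(\sqrt\gamma+\sqrt{2\rho})^2}\}$ vertices has cost $O(n^{\rho+\eps},n^{\gamma+\eps})$.
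\end{theorem}

We turn to the CONGEST model. By Lemma \ref{lem:exact} it is enough to compute a 2-approximate ball of radius $R$ around a set $S$, under positive weights. Sample \emph{skeleton} vertices at rate $k/n$, and put $h=C(n/k)\log n$. Whp every pair has a shortest path that meets the skeleton once in every $h$ hops.

Let $d_i$ be the distance under the weights $\lceil w/2^i\rceil$, and let $\tilde d=\min\{2^id_i:i\ge0,\ d_i\le3h\}$. Then $\tilde d\ge d$, and $\tilde d(u,v)$ is at most twice the length of any $u$--$v$ path with at most $h$ hops. In $\tO(k+h+D)$ rounds, every vertex $v$ can learn $\tilde d(S,v)$, and $\tilde d(x,v)$ and $\tilde d(v,x)$ for all skeleton vertices $x$. This is done by bounded-depth searches with random start times \cite{Nan}; see \cite{FN} for directed graphs.

We now solve SP on the skeleton, with weights $\tilde d$ and labels $\ell(x)=\min\{\tilde d(S,x),2R+1\}$. A blackboard round with $a$ words takes $O(D+a)$ network rounds, by pipelining over a BFS tree. The vertices $v$ with
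\[
\min\Big\{\tilde d(S,v),\ \min_x\{d_\ell(x)+\tilde d(x,v)\}\Big\}\le2R
\]
form a 2-approximate ball.

Let $D=n^\delta$, and choose $k=n^{1-\tau}$, $\gamma=2\tau-1$ and $\rho=\tau-\delta$. By Theorem \ref{thm:trade}, the total time is $O(n^{\tau+\eps})$ whenever $\max\{1/2,\delta\}\le\tau\le1$ and
\[
\sqrt{2\tau-1}+\sqrt{2(\tau-\delta)}\ \ge\ \sqrt{1-\tau}.
\]
For $1/4\le\delta\le2/3$, the least such $\tau$ is the smaller root of $9\tau^2-(12+4\delta)\tau+4+4\delta^2=0$, which is (\ref{eq:tau}). For other $\delta$ it is $\max\{1/2,\delta\}$. To obtain a tree, run the algorithm with weights $nw+1$ and let each vertex choose a tight incoming edge. We have proved our main result.

\begin{theorem}\label{thm:main}
Fix $\eps>0$. In a directed or undirected CONGEST network with hop-diameter $D=n^\delta$ and nonnegative polynomially bounded integer weights, exact single-source distances and a shortest paths tree can be computed whp in $O(n^{\tau+\eps})$ rounds. Here
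\[
\tau=\tfrac29\Big(3+\delta-\sqrt{6\delta-8\delta^2}\Big)\quad\text{for }1/4\le\delta\le2/3,
\]
and $\tau=\max\{1/2,\delta\}$ otherwise.
\end{theorem}

\section{A Lower Bound}\label{sec:lower}

\subsection{The Query Problem}

Let $L$ be large, $\sigma=4^L$ and $b=10L$. By the pigeonhole principle, there is a set $\mathcal P\subseteq[\sigma]^b$ of at least $\sigma^{b-2}/b$ \emph{directions} of equal Euclidean norm. Likewise, for each $p\in\mathcal P$ there is a set $Y_p\subseteq[\sigma^2]^b$ of $m$ points on which $\langle p,\cdot\rangle$ is constant. We can take $m\ge\sigma^{2b-3}/(2b)$ to be a multiple of $|\mathcal P|$. Fix a map $j\mapsto p(j)$ from $[m]$ to $\mathcal P$ that takes each value equally often.

Consider a tree of depth $L$. Every internal node has $m$ \emph{control} children, indexed by $[m]$, and $m|\mathcal P|$ \emph{data} children, indexed by the pairs $(p,y)$ with $y\in Y_p$. The input assigns a bit to each leaf. It is promised that every internal node has exactly one control child $j$ of value 1. The value of the node is then the OR of its data children with direction $p(j)$. Let $f$ be the value of the root.

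\begin{lemma}\label{lem:rounds}
Let $\Lambda=10L2^L$. A randomized algorithm that reads $q<|\mathcal P|m^L/\Lambda^L$ input bits, in fewer than $2^L$ rounds of parallel queries, errs on $f$ with probability at least $0.45$ on some input.
\end{lemma}
\begin{proof}
Each internal node $\nu$ picks $j_\nu,j'_\nu\in[m]$ independently and uniformly. Let $\nu0$ be its control child $j_\nu$, and let $\nu1$ be its $j'_\nu$-th data child with direction $p(j_\nu)$. The \emph{main leaf} of a node $\nu$ is $\nu11\cdots1$. The input $z^0$ has ones exactly at the main leaves of the nodes $\nu0$, for all internal $\nu$. The input $z^1$ also has a one at the main leaf of the root. By induction on height, the promise holds and every node has the value of its main leaf. So $f(z^0)=0$ and $f(z^1)=1$.

Fix a deterministic algorithm and run it on $z^1$. It suffices to show that it queries the main leaf of the root with probability at most $1/10$.

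Read $a\in\{0,1\}^L$ as a binary number, and let $\lambda_a$ be the leaf reached from the root by following $a$. For $a\ge1$, let $T_a$ be the first round in which some $\lambda_{a'}$ with $a'\ge a-1$ is queried, or the last round if there is none. Let $E_a$ be the event that $\lambda_a$ is queried in round $T_a$.

If the main leaf $\lambda_{2^L-1}$ of the root is queried, then some $\lambda_a$ is queried in a round $t\le a$. For the earliest such $t$, no $\lambda_{a'}$ with $a'\ge t-1$ was queried before, so $E_a$ occurs. It remains to prove $\Pr[E_a]\le L/\Lambda$.

Let $\nu_i$ be the ancestor of $\lambda_a$ at depth $i$, and let $N_i$ count the queries in its subtree through round $T_a$. Suppose the last 1 of $a$ leads from depth $i^*$ to depth $i^*+1$. Put $m_{i^*}=m|\mathcal P|$, and $m_i=m$ for other $i$. Put $q_0=q$ and $q_{i+1}=\Lambda q_i/m_i$. Then $q_L<1$, while $E_a$ implies $N_L\ge1$. So we only need
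\[
\Pr[N_i\le q_i\text{ and }N_{i+1}>q_{i+1}]\le1/\Lambda\qquad\text{for each }i<L.
\]

Fix $\nu=\nu_i$ and the choices of all other nodes. If $\nu_{i+1}=\nu0$ or $i=i^*$, let $z'$ be $z^1$ with the main leaves of $\nu0$ and $\nu$ set to zero. Otherwise fix $j_\nu$ too, and set only the main leaf of $\nu$ to zero. In both cases $z'$ does not depend on the remaining randomness, and $\nu_{i+1}$ is uniform among $m_i$ children of $\nu$.

The altered leaves have index at least $a-1$. Hence the runs on $z^1$ and $z'$ ask the same queries through round $T_a$. If $N_i\le q_i$, the queries counted by $N_{i+1}$ are among the first $\lfloor q_i\rfloor$ queries below $\nu$ in the run on $z'$. In expectation at most $q_i/m_i$ of these fall in the subtree of $\nu_{i+1}$. Markov's inequality completes the proof.
\end{proof}

\subsection{The Graph}\label{sec:graph}

Let $\mathrm{IP}_g$ be the inner product modulo 2 of two $g$-bit strings. In $f\circ\mathrm{IP}_g$, each input bit of $f$ is the inner product of a string held by Alice and a string held by Bob. We use the lifting theorem in its round-preserving form.

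\begin{theorem}[{\cite[Theorem 1.2 and Section 5]{CFKMP}}]\label{thm:lift}
There is a constant $c_0$ such that the following holds for every partial function $f$ on $t$ bits and every $g\ge c_0\log t$. Suppose $f\circ\mathrm{IP}_g$ has a public-coin protocol with error $1/3$, $\rho$ rounds and $C$ bits. Then $f$ has a randomized query algorithm with error $1/3+2^{-\Omega(g)}$, $O(\rho)$ rounds and $O(C/g+1)$ queries in total.
\end{theorem}

Our tree has $2^{O(L^3)}$ leaves, so we take $g=\Theta(L^3)$. For each node of height $i$ we build a layered digraph $H_i$ of length $r_i$ on a fixed vertex set. Each edge is known to one of the players. The source will reach the sink exactly when the node has value 1.

The graph $H_0$ computes $\mathrm{IP}_g(x,x')$, with width 4 and length $2g$. For each coordinate $e$, Alice's edges lead from the current parity $\pi$ to $(\pi,x_e)$. Bob's edges lead from $(\pi,\xi)$ to $\pi\oplus\xi x'_e$.

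The graph $H_{i+1}$ has a source, three parts in series, and a sink.
\begin{enumerate}
\item The first part contains disjoint graphs $H_i$ for the $m$ control children. The new source points to their sources.
\item Each layer of the second part is the product of $[2\sigma^2]^b$ with the corresponding layer of $H_i$. The graph of data child $(p,y)$ is embedded by placing its vertex $v$ of layer $t$ at $(y+tp,v)$. The sink of control $j$ points to the sources of all data children with direction $p(j)$.
\item The third part contains second copies of the control graphs. The sinks of all data children with direction $p(j)$ point to the source of copy $j$. The sinks of these copies point to the new sink.
\end{enumerate}
We have $r_{i+1}=3r_i+4$, so $r_L\le3^L(2g+2)\le\sigma$. In particular, the embeddings stay inside the grid.

Let $j$ be the control of value 1, and let $p=p(j)$. By induction, a source--sink path uses control $j$ in both outer parts. So it enters the second part over $Y_p$ and leaves it over $Y_p+r_ip$. Its displacement therefore has inner product $r_i\|p\|^2$ with $p$. A step in direction $p'$ contributes $\langle p,p'\rangle\le\|p\|^2$, with equality only for $p'=p$. Hence the path stays in the graph of a single data child $(p,y)$, which must have value 1. Conversely, any such child gives a source--sink path.

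The graph $H_L$ fits on $k=4(\sigma+1)(2\sigma^2)^{bL}=2^{\Theta(L^3)}$ vertices. Since $(2\sigma^2)^b\le2^{17L}m$, $|\mathcal P|\ge2^{20L^2-O(L)}$ and $\Lambda^L=2^{(1+o(1))L^2}$, we have
\[
|\mathcal P|m^L/\Lambda^L\ \ge\ k\cdot2^{(2-o(1))L^2}.
\]
As $H_L$ is layered, its source reaches its sink exactly when their undirected distance is $r_L$. Lemma \ref{lem:rounds} and Theorem \ref{thm:lift} now give the following.

\begin{theorem}\label{thm:cc}
There is a constant $c_1>0$ such that, for every large $L$ and the above $k=2^{\Theta(L^3)}$, no public-coin two-party protocol with $c_12^L$ rounds and $k2^{L^2}$ bits decides $s$--$t$ reachability on $k$ vertices with error $1/3$. The same holds for the exact $s$--$t$ distance in unweighted undirected graphs.
\end{theorem}

A streaming algorithm with $p$ passes and $s$ bits of memory yields a protocol with $2p$ rounds and $2ps$ bits. So $\tO(k)$ memory forces $2^{\Omega(\log^{1/3}k)}$ passes, for these values of $k$.

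\subsection{The Network}

Put $J=2^L$ and $h=kJ$. Replace each of the $k$ vertices by a path, or \emph{wire}, with edges of weight 0 and one vertex in each \emph{column} $0,\dots,Jh$. Place Alice's edges in column 0 and Bob's edges in column $Jh$, undirected and with weight 1.

In each column $0,h,\dots,Jh$ add a \emph{hub} adjacent to all $k$ wires. Join each hub to a common root by a \emph{spoke}, which is a path with $h$ inner vertices. All these additional edges have weight $k>r_L$. The network has $n=\Theta(h^2)$ vertices and hop-diameter $\Theta(h)$. The distance between the wires of the source and the sink is $r_L$ exactly when $f=1$.

Suppose an SSSP algorithm runs in $T<Jh/2$ rounds. The players simulate it with public coins. After round $t$, Alice holds the states of the wire vertices and hubs in columns below $Jh-t$, and Bob holds those in columns above $t$. Each hub is held by one of them throughout. To continue the simulation, a player needs only the messages that the spokes send to the hubs that this player holds.

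Divide time into epochs of $h$ rounds, and suppose both players know the states of the root and of all spokes when an epoch begins. Nothing that the root receives during the epoch can affect a hub before the epoch ends. So each player simulates the epoch alone. They then exchange the messages that the hubs sent into the spokes, and both update the spokes and the root.

At the end Alice knows the outputs in column 0. The protocol has $O(1+T/h)$ rounds and $O(TJ\log n)=O(kJ^3\log n)$ bits, which is less than $k2^{L^2}$. By Theorem \ref{thm:cc}, $T=\Omega(2^Lh)$. Since $\log n=\Theta(L^3)$, we conclude:

\begin{theorem}\label{thm:lower}
For infinitely many $n$, every randomized CONGEST algorithm that solves exact SSSP with probability at least $2/3$ needs $\sqrt n\cdot2^{\Omega(\log^{1/3}n)}$ rounds on some undirected $n$-vertex network with hop-diameter $\Theta(\sqrt n)$ and weights in $\{0,\dots,n\}$. In particular, exact SSSP has no $\tO(\sqrt n+D)$-round algorithm.
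\end{theorem}

\appendix
\section{Some Proofs}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:shift}]
Let $\lambda=r/(C\log n)$, and let $E_y$ be independent exponential variables of mean 1. The delay $\ell_y$ is $r/2+\lambda\ln E_y$, rounded down to a multiple of $\eta$. Whp it lies in $[0,r]$. Put $a_y(v)=e^{-h_y(v)/\lambda}$ and $A(v)=\sum_ya_y(v)$.

Consider an edge $(u,v)$ of $P$ of weight $w$, and put $a'_y=e^{-(w+\eta)/\lambda}a_y(u)\le a_y(v)$. Suppose that $E_y/a'_y<E_z/a_z(v)$ for all $z\ne y$. Then, before rounding, $y$ wins at both $u$ and $v$ by a margin greater than $\eta$. So both vertices join $y$. These events are disjoint for different $y$, and each has probability at least $a'_y/A(v)$. The edge is therefore cut with probability at most
\[
1-e^{-(w+\eta)/\lambda}\frac{A(u)}{A(v)}\ \le\ \frac{w+\eta}{\lambda}+\ln A(v)-\ln A(u).
\]
Sum over $P$, and use $e^{-2r/\lambda}\le A\le n^{O(1)}$.
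\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:exact}]
Add a virtual source $s$ with an edge of weight $\ell(v)$ to each $v$. First suppose that weights are positive, and let $n^2\le R\le n^{O(1)}$. We compute an integer function $\psi\ge0$ with $\psi(s)=0$ such that
\begin{equation}\label{eq:psi}
\psi(v)-\psi(u)\le w(u,v)\ \text{ on all edges},\qquad \psi(v)\ge\frac R{8Q^3}-1\ \text{ if }d(s,v)>R/2.
\end{equation}

Call a chain $\{s\}=X_0\subseteq\dots\subseteq X_m=V\cup\{s\}$ \emph{$\rho$-padded} if $\Ball(X_t,\rho)\subseteq X_{t+1}$ for all $t<m$. Put $\rho_j=(Q(K+1))^j$, and let $L$ be maximal with $\rho_L\le R/2$. Then $1\le L=O(\log^{0.1}n)$ and $(K+1)^{L+1}\le Q$. The chain with $m=1$ is $\rho_L$-padded.

We refine a $\rho_j$-padded chain by inserting sets $Y_1,\dots,Y_{Q-1}$ between $Y_0=X_t$ and $X_{t+1}$. To get $Y_{a+1}$, work in $G[X_{t+1}\setminus Y_a]$. Take the vertices entered from $Y_a$ by an edge of weight at most $\rho_{j-1}$, compute an approximate ball of radius $\rho_{j-1}$ around them, and add it to $Y_a$. By induction,
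\[
Y_a\subseteq\Ball(X_t,a(K+1)\rho_{j-1}).
\]
So paths of length at most $\rho_{j-1}$ from $Y_a$ stay inside $X_{t+1}$, and the new chain is $\rho_{j-1}$-padded. The graphs for different $t$ are disjoint, so one call serves all $t$.

After $L$ refinements, let $\phi(v)\le Q^L$ be the index of the first set containing $v$. An edge of weight at most $\rho_j$ advances at most one step in the $\rho_j$-padded chain, so it raises $\phi$ by at most $2Q^j$. Hence an edge of any weight $w\ge1$ raises $\phi$ by at most $2Qw$. A vertex with $d(s,v)>R/2$ is outside all sets inserted by the first refinement, so
\[
\phi(v)\ge Q^L/2\ge R/(4Q^2).
\]
Thus $\psi=\lfloor\phi/(2Q)\rfloor$ satisfies (\ref{eq:psi}).

To solve SP, multiply all weights by $n^3$, and let $R$ bound the distances from $s$. While $R\ge n^2$, add 1 to every weight, compute $\psi$, and replace $w(u,v)$ by $w(u,v)+\psi(u)-\psi(v)$. All distances from $s$ are then at most
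\[
R-\frac R{8Q^3}+n+1\ \le\ \Big(1-\frac1{16Q^3}\Big)R,
\]
and this becomes the new $R$. The loop stops after $O(Q^3\log n)$ iterations. The added units change a distance by $O(nQ^3\log n)$ in total. So the sum of the values $\psi(v)$ over all iterations is within $2n^2$ of $n^3d_\ell(v)$, and rounding gives $d_\ell(v)$.
\end{proof}

\end{document}
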